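\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Blow-off for the steady Prandtl equations]{Boundary behavior at the blow-off point for the steady Prandtl equations with uniform injection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the singularity at which the steady boundary layer on a flat plate with uniform injection leaves the wall. At distance $t$ upstream of the blow-off point, the wall shear is asymptotic to
$$e^{-2-\gamma_E}\,t\,\exp\big(-\sqrt{2|\log t|}\,\big),$$
where $\gamma_E$ is Euler's constant. This corrects the law $(t/|\log t|)^2$ predicted by Catherall, Stewartson and Williams in 1965. For general monotone inflow, the shear either vanishes to infinite order or follows one of a discrete list of rates. The 1965 law is the second on this list, and the first is generic.
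\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the steady Prandtl equations with zero pressure gradient and uniform injection through the wall,
\begin{equation}\label{eq:prandtl}
\left\{\begin{aligned}
&uu_x+vu_y=u_{yy},\qquad u_x+v_y=0 &&\text{for } x>0,\ y>0,\\
&u(x,0)=0,\quad v(x,0)=1,\quad u(x,\infty)=1,\quad u(0,y)=u_0(y).
\end{aligned}\right.
\end{equation}
We call $u_0\in C^3([0,\infty))$ \emph{admissible} if it is nonnegative and nondecreasing, $u_0(\infty)=1$, and $u_0(0)+u_0'(0)>0$. The choice $u_0\equiv1$ describes a porous flat plate with leading edge at $x=0$. Each admissible profile generates a unique solution with positive wall shear
$$\lambda(x)\coloneqq u_y(x,0)$$
on a maximal interval $(0,X)$, where $0<X\le4$ (Lemmas \ref{lem:exist} and \ref{lem:reg}). At $x=X$ the injected fluid lifts the layer off the wall. This form of separation is called \emph{blow-off}.

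The local structure of solutions near a separation point is one of the open problems of Oleinik and Samokhin \cite[p.~501]{OS99}. For separation caused by an adverse pressure gradient, Goldstein \cite{Gol48} predicted a square-root law. Dalibard and Masmoudi \cite{DM19} proved it for well-prepared data, Shen, Wang and Zhang \cite{SWZ21} proved an upper bound for general monotone data, and Duong, Ghoul, Iyer and Maekawa \cite{DGIM26} have recently studied separation beyond the square-root law. These works rely on the pressure gradient, which is absent from \eqref{eq:prandtl}.

Blow-off was analyzed by Catherall, Stewartson and Williams \cite{CSW65}. For $u_0\equiv1$ they computed $X\approx0.7456$ and inferred from matched expansions that
\begin{equation}\label{eq:csw}
\lambda\sim \mathrm{const}\cdot\Big(\frac{t}{|\log t|}\Big)^2\qquad\text{as } t\coloneqq X-x\to0 .
\end{equation}
They reported that they could neither complete the matching to the outer zone nor fully reconcile \eqref{eq:csw} with their computations. To our knowledge, no blow-off rate has been proved for any inflow.

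Our first theorem settles the flat plate problem and shows that \eqref{eq:csw} fails for it.

\begin{theorem}[The blow-off law]\label{thm:main}
Let $u_0$ be admissible with $u_0''\le u_0'$; for instance, let $u_0\equiv1$, or let $u_0$ be concave. Then
\begin{equation}\label{eq:law}
\lambda=\big(e^{-2-\gamma_E}+o(1)\big)\,t\,\exp\big(-\sqrt{2|\log t|}\,\big)\qquad\text{as } t=X-x\to0,
\end{equation}
where $\gamma_E$ is Euler's constant. Moreover, for each $\eta\in(0,1)$, the level curve $\{u=\eta\}$ lies at height $y=|\log t|+\sqrt{2|\log t|}+O(1)$.
\end{theorem}

\begin{remark}
The constant in \eqref{eq:law} does not depend on $u_0$. For injection speed $V$ and outer speed $U$, scaling multiplies it by $V^3$.
\end{remark}

The second theorem covers every admissible inflow.

\begin{theorem}[Classification of rates]\label{thm:class}
Let $u_0$ be admissible. There is a unique $k\in\{0,1,2,\dots\}\cup\{\infty\}$, the \emph{order} of the blow-off, such that as $t\to0$:
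\begin{enumerate}
\item[(i)] if $k=0$, then \eqref{eq:law} holds;
\item[(ii)] if $1\le k<\infty$, then $\lambda=(c+o(1))\,t^{k+1}|\log t|^{-(k+1)/k}$ for some $c>0$;
\item[(iii)] if $k=\infty$, then $\lambda=O(t^N)$ for every $N$.
\end{enumerate}
\end{theorem}

Thus \eqref{eq:csw} is the case $k=1$. The proof shows that this case forces $u_y-u_{yy}$ to change sign near the blow-off point, which does not happen on the flat plate.

The third theorem shows that positive orders are exceptional. In its statement, $w_0$ denotes $u_0^2$ as a function of $\psi=\int_0^yu_0$.

\begin{theorem}[Genericity]\label{thm:generic}
Let $u_0^\theta$, $\theta\in[0,1]$, be admissible profiles such that
$$w_0^{\theta'}-w_0^{\theta}\ge(\theta'-\theta)\varphi\qquad\text{for }\theta<\theta',$$
where $\varphi\ge0$ is continuous on $(0,\infty)$ and not identically zero. Then for every integer $j\ge1$, the set $\{\theta:k(\theta)\ge j\}$ has Hausdorff dimension at most $1/(j+1)$. In particular, \eqref{eq:law} holds for all $\theta$ outside a set of dimension at most $1/2$.
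\end{theorem}

\begin{remark}
Theorem \ref{thm:generic} applies to $u_0^\theta(y)=u_0((1+\theta)y)$ whenever $u_0$ is admissible and $u_0'(0)>0$. We do not construct solutions of positive order, and we do not exclude $k=\infty$ for inflows outside the class of Theorem \ref{thm:main}.
\end{remark}

The method comes from the work of Lee and Yun \cite{LY23} on equations of the form $z_t=x_n^\gamma F(D^2z)$ with $\gamma<1$. They control solutions at the boundary by an upper barrier and a Hopf barrier. They then observe that the time derivative vanishes on the boundary and solves an equation of the same type. Once it is bounded by the barriers, the original equation can be treated as an elliptic one on each time slice. In \eqref{eq:prandtl}, $x$ plays the role of time, and for $x<X$ this scheme applies with $\gamma=1/2$.

The main difficulty is that at $x=X$ the degeneracy reaches the endpoint $\gamma=1$. The limiting equation is the radial heat equation in the plane, in which the wall becomes a point of zero capacity. The boundary condition therefore disappears in every blow-up limit, and no H\"older estimate is available. We use the scheme of \cite{LY23} to show that the $x$-derivative $g$ of the stream function still tends to zero, and that the averaged slope of $\lambda$ is smaller than $g$ by a logarithm. This gain lets us recover the lost boundary condition from an integral identity.

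The rates in Theorem \ref{thm:class} are those of the area of a melting disc of ice; see Herrero and Vel\'azquez \cite{HV97}, Andreucci, Herrero and Vel\'azquez \cite{AHV01}, and Had\v zi\'c and Rapha\"el \cite{HR19}. The idea of projecting a time-integrated unknown onto Laguerre modes comes from that literature. The constant $e^{-2-\gamma_E}$ also occurs in Keller--Segel blow-up \cite{CGMN22}; see \cite{Miz22} for general radial solutions of that system. We use none of these results in the proofs.

Section \ref{sec:pre} introduces the variables and constructs the solution. Section \ref{sec:bdry} contains the boundary estimates and defines the order $k$. The three theorems are proved in Section \ref{sec:rate}.

\section{Preliminaries}\label{sec:pre}
The letters $c,C$ denote positive constants that may depend on the solution. We write $f\asymp h$ if $cf\le h\le Cf$.

\subsection{Von Mises and Crocco Variables}
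Let $\psi=\int_0^yu\,dy$ and $w=u^2$. Then \eqref{eq:prandtl} becomes
\begin{equation}\label{eq:vm}
w_x+w_\psi=\sqrt w\,w_{\psi\psi},\qquad w(x,0)=0,\qquad w(0,\psi)=w_0(\psi).
\end{equation}
Here $u_y=w_\psi/2$ and $u_{yy}=\sqrt w\,w_{\psi\psi}/2$. The original variables are recovered from $y=\int_0^\psi w^{-1/2}$ and $v=1+u\,\partial_xy$. For admissible $u_0$, the function $w_0\in C^3((0,\infty))$ is nondecreasing, tends to $1$, and satisfies $w_0\ge c\min\{\psi,1\}$.

\begin{definition}
An \emph{attached solution} on $(0,X)$ is a smooth function $w:(0,X)\times(0,\infty)\to(0,1]$ that solves \eqref{eq:vm}, takes its data continuously except possibly at $(0,0)$, and satisfies $w\ge c(X')\min\{\psi,1\}$ for $x\le X'$, for each $X'<X$.
\end{definition}

When $w_\psi>0$, we may use $\eta=u\in(0,1)$ as a variable. Let $\Psi(x,\eta)$ and $\tau(x,\eta)$ denote $\psi$ and $u_y$ in these coordinates, and put $g\coloneqq\Psi_x=-w_x/w_\psi$. From \eqref{eq:vm} and cross-differentiation,
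\begin{equation}\label{eq:crocco}
\Psi_\eta=\frac\eta\tau,\qquad g=1-\tau_\eta,\qquad \tau_x=\frac{\tau^2}{\eta}\tau_{\eta\eta}.
\end{equation}
Let $\mathcal Lz\coloneqq z_x-(\eta^{-1}\tau^2z_\eta)_\eta$. Then \eqref{eq:crocco} gives $\mathcal L\Psi=1-2\tau_\eta$ and $\mathcal L(\eta^2/\tau)=-\tau_\eta$, and
\begin{equation}\label{eq:L}
\mathcal Lg=0,\qquad \mathcal LZ=1\quad\text{for } Z\coloneqq\Psi-2\eta^2/\tau .
\end{equation}

\subsection{Known Regularity Results}
By \emph{interior estimates} we mean the Krylov--Safonov and Schauder estimates for uniformly parabolic equations \cite{Lie96}. At the wall we use the following case of \cite[Theorem 1.1]{LY23}, with $n=1$ and $\gamma=1/2$.

\begin{theorem}[Boundary $C^{1,\alpha}$-estimate]\label{thm:LY}
Let $z\in C([-1,0]\times[0,1])$ be smooth for $\psi>0$ and vanish at $\psi=0$. Suppose that $|z|+|z_x-a\psi^{1/2}z_{\psi\psi}|\le N$, where $0<a_1\le a(x,\psi)\le a_2$. Then there is a number $b$ with $|b|\le CN$ such that
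$$|z(x,\psi)-b\psi|\le CN(\psi+|x|^{2/3})^{1+\alpha},$$
where $\alpha\in(0,1/2]$ and $C$ depend only on $a_1,a_2$.
\end{theorem}

We also need the usual $L^1$ comparison for porous medium equations; cf.\ \cite{Vaz07}.

\begin{lemma}[Comparison principle]\label{lem:comp}
Let $w_1\le1$ be a subsolution and $w_2$ a supersolution of the equation in \eqref{eq:vm} on $(0,a)\times(0,b)$, where $b\le\infty$. Suppose that both are positive, have locally bounded derivatives $\partial_x,\partial_\psi^2$, and are continuous up to the parabolic boundary except at $(0,0)$. If $w_1\le w_2$ there, then $w_1\le w_2$ everywhere.
\end{lemma}

\begin{proof}
Put $z=(\sqrt{w_1}-\sqrt{w_2})^+$ and $\zeta=\frac12(w_1-w_2)^+\le z$. Kato's inequality gives $z_x+z_\psi\le\zeta_{\psi\psi}$. Test this with $e^{-\psi}$, cut off linearly near the lateral boundary. Since $z$ and $\zeta$ are nonnegative and vanish there, removing the cutoff gives $\frac d{dx}\int ze^{-\psi}\le\int(\zeta-z)e^{-\psi}\le0$.
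\end{proof}

\subsection{Existence of Attached Solutions}
For data satisfying a compatibility condition at the corner, local existence is due to Oleinik \cite[Theorem 2.1.1]{OS99}. We include a proof that covers the leading edge.

\begin{lemma}\label{lem:exist}
Let $u_0$ be admissible. There are $X\in(0,4]$ and an attached solution $w$ on $(0,X)$ of which every attached solution is a restriction. Moreover:
\begin{enumerate}
\item[(i)] $w\le2\psi/\sqrt x$, $w_\psi>0$, and $w\to1$ uniformly as $\psi\to\infty$;
\item[(ii)] for large $\psi_1$, $w$ extends smoothly to $(0,X]\times[\psi_1,\infty)$, with $w_\psi>0$;
\item[(iii)] there is no $c>0$ such that $w\ge c\min\{\psi,1\}$ for all $x<X$;
\item[(iv)] $X$ and $w$ are nondecreasing with respect to $w_0$;
\item[(v)] if $u_0''\le u_0'$, then $w_x\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w^\varepsilon\in[\varepsilon,1]$ solve the uniformly parabolic problem with wall value $\varepsilon$ and initial value $\max\{w_0,\varepsilon\}$. By comparison, $w^\varepsilon$ is nondecreasing in $\psi$, $\varepsilon$ and $w_0$. Let $w=\lim_{\varepsilon\to0}w^\varepsilon$, and let $X$ be the supremum of those $X'$ for which $w\ge c(X')\min\{\psi,1\}$ on $x\le X'$. Then (iv) holds.

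Suppose that $w(x_0,\cdot)\ge c\min\{\psi,1\}$. Choose a smooth $f$ on $(0,1)$ with $0<f\le c\psi$, equal to $\frac c2\psi+\psi^{5/4}$ near $0$ and to $(1-\psi)^2$ near $1$. The function $e^{-N(x-x_0)}f$ is a subsolution where
$$-Nf+f'-e^{-N(x-x_0)/2}\sqrt f\,f''\le0 .$$
For $0\le x-x_0\le1/N$, this holds near both endpoints independently of $N$, and elsewhere if $N=N(c)$ is large. Hence $X\ge x_0+1/N$. This proves $X>0$ and, once $X$ is known to be finite, (iii).

Let $\Theta(\xi)=2\xi-\xi^2$ for $\xi\le1$ and $\Theta(\xi)=1$ for $\xi\ge1$. Then $\varepsilon+\Theta(\psi/\sqrt x)$ is a supersolution, so $w\le2\psi/\sqrt x$. The linear maximum principle gives $1-w^\varepsilon\le1-w_0(R)+e^{2x+R-\psi}$ for every $R>0$. Interior estimates now show that $w$ is an attached solution and is smooth in the region of (ii). The strong maximum principle gives $w_\psi>0$ in (i) and (ii).

Any attached solution lies below every $w^\varepsilon$. Hence it exists at most up to $X$, and it equals $w$ by Lemma \ref{lem:comp}. If $X>4$, comparison with the solution $(1+\psi/2-x/4)^2$ gives $w(4,\psi)\le\psi^2/4$, which is impossible.

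Finally, if $u_0''\le u_0'$, then $w_0$ is a stationary supersolution. Thus $w(h,\cdot)\le w_0$, and so $w(x+h,\cdot)\le w(x,\cdot)$ for $h>0$.
\end{proof}

\section{Boundary Estimates}\label{sec:bdry}
In this section we estimate $g$ by barriers and transfer the estimates to $\lambda$ by integrating in the normal variable.

\subsection{Regularity before Blow-off}

\begin{lemma}\label{lem:reg}
Locally uniformly in $x\in(0,X)$, we have $|w_x|\le C\psi^{3/4}$ near the wall. The functions $\tau$ and $g$ are continuous on $(0,X)\times[0,1)$, with $\tau(x,0)=\lambda(x)>0$ and $g(x,0)=0$.
\end{lemma}

\begin{proof}
We work on a compact interval $[x_1,x_2]\subset(0,X)$ and for $\psi\le1$, where $w\asymp\psi$. Interior estimates for $r^{-1}w(x_0+r^{3/2}x,r\psi)$ give $|w_\psi|\le C$ and $|w_x|\le C\psi^{-1/2}$. Hence Theorem \ref{thm:LY} applies at each wall point, with $a=\sqrt{w/\psi}$. Denote the resulting slope by $2\lambda(x_0)\ge c$. Interior estimates for $w-2\lambda(x_0)\psi$ give
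$$|w_\psi-2\lambda|\le C\psi^\alpha,\qquad |w_{\psi\psi}|\le C\psi^{\alpha-1}.$$
In particular, $w_\psi$ is continuous and positive up to the wall.

The difference quotient $z=h^{-1}(w(x+h,\psi)-w(x,\psi))$ solves
$$\mathcal Mz\coloneqq z_x+z_\psi-\sqrt w\,z_{\psi\psi}-Vz=0,\qquad |V|\le C\psi^{\alpha-3/2},$$
and $|z|\le C\psi^{-1/2}$ uniformly for small $h$. For $\psi\le\psi_0$, with $\psi_0$ small,
$$\mathcal M\psi^{3/4}\ge c\psi^{-3/4},\qquad |\mathcal M((x-x_1)z)|\le C\psi^{-1/2}.$$
The quotient $(x-x_1)|z|/\psi^{3/4}$ vanishes at $x=x_1$. It also vanishes at $\psi=0$, since $|z|\le C\psi/h$, and it is at most $C$ at $\psi=\psi_0$. If its maximum $N>0$ is attained elsewhere, then $Nc\psi^{-3/4}\le C\psi^{-1/2}$ at that point. So $N\le C$ in every case. Letting $h\to0$ gives the bound for $w_x$, and $g=-w_x/w_\psi$ gives the rest.
\end{proof}

It follows that $u_{yy}$ is continuous up to the wall and that $\partial_xy=O(\psi^{1/4})$. Thus $(u,v)$ is a classical solution of \eqref{eq:prandtl} for $0<x<X$.

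\begin{lemma}\label{lem:bounds}
Let $\eta_0\in(0,1)$. In $[X/2,X)\times[0,\eta_0]$ we have
\begin{equation}\label{eq:bounds}
|g|\le C,\qquad \tau\asymp\lambda+\eta,\qquad \lambda\le C(X-x).
\end{equation}
\end{lemma}

\begin{proof}
We may take $\eta_0$ close to $1$. By Lemma \ref{lem:exist}(ii), $\tau$ is then smooth and positive near $[X/2,X]\times\{\eta_0\}$. The maximum principle for $g$ and for $\tau-c\eta$ gives $|g|\le C$ and $\tau\ge c\eta$. Since $|\tau-\lambda|\le C\eta$, we obtain $\tau\asymp\lambda+\eta$.

By Lemma \ref{lem:exist}(iii), $\lambda(x_n)\to0$ along some sequence $x_n\to X$. Hence $\liminf\Psi(x_n,\eta)\ge c\eta$. As $|\Psi_x|\le C$,
$$c\eta-C(X-x)\le\Psi(x,\eta)\le C\eta^2/\lambda(x).$$
Taking $\eta$ to be a large multiple of $X-x$ proves the last bound.
\end{proof}

From now on, all functions are written in terms of $t=X-x$, so that $\partial_x=-\partial_t$ and $\lambda(0)=0$. For small $r_0$ and $0<r\le r_0$, set
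$$Q_r\coloneqq\{0<t\le r,\ 0\le\eta\le r\},\qquad \|z\|_r\coloneqq\sup_{Q_r}|z|,\qquad M(r)\coloneqq\|g\|_r .$$
The rescaled shear $\tau^r(t,\eta)=r^{-1}\tau(rt,r\eta)$ solves the last equation in \eqref{eq:crocco}, and $c\eta\le\tau^r\le C(t+\eta)$. By interior estimates, $\tau$ extends smoothly to $\{t=0,\ \eta>0\}$. Moreover, as $r\to0$, the family $\tau^r$ is precompact in $C^\infty_{\rm loc}(\{t\ge0,\ \eta>0\})$.

\subsection{Wall Estimate and Hopf Principle}
The next two lemmas take the place of the two barriers of \cite{LY23}.

\begin{lemma}[Wall estimate]\label{lem:wall}
Let $0<r<r'\le r_0$, $0<\delta\le r'$, and $\mu=\sup_{0<t\le r'}|g(t,\delta)|$. Then
$$|g|\le\mu+\frac{C\delta}{r'-r}\big(M(r')-\mu\big)\qquad\text{in }(0,r]\times[0,\delta].$$
\end{lemma}

\begin{proof}
Choose $\zeta(t)$ with $\zeta=1$ for $t\le r$, $\zeta(r')=0$, and $0\le\zeta_x\le2/(r'-r)$. Then
$$\mathcal L\big(\zeta(\pm g-\mu)\big)\le N\coloneqq\frac{2(M(r')-\mu)}{r'-r}$$
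in $(0,r')\times(0,\delta)$, and $\zeta(\pm g-\mu)\le0$ on the parabolic boundary. By \eqref{eq:bounds}, $|Z|\le C\eta$. Hence \eqref{eq:L} and the maximum principle give $\zeta(\pm g-\mu)\le N(Z+C\delta)\le2CN\delta$.
\end{proof}

\begin{lemma}[Hopf principle]\label{lem:hopf}
Let $\varepsilon\in(0,1)$, $\delta=(\varepsilon/7)^{1/\varepsilon}$, $d\ge0$, and $\Omega=Q_r\cap\{\eta\ge\delta(t+d)\}$. Let $B$ be smooth with $|B/\eta-1|+|B_\eta-1|\le\delta$ in $\Omega$. Suppose that $z\ge0$ solves $z_x=(Bz_\eta)_\eta$ in $\Omega$, and that $z\ge\mu>0$ in $\Omega\cap\{\eta\ge\delta r\}$. Then
$$z\ge\tfrac12\mu(\eta/r)^\varepsilon\qquad\text{in }Q_r\cap\{\eta\ge t+d\}.$$
\end{lemma}

\begin{proof}
The function $\Phi=\eta^\varepsilon-\delta^\varepsilon(t+d+\eta)^\varepsilon$ satisfies
$$\Phi_x-(B\Phi_\eta)_\eta\le\varepsilon\eta^{\varepsilon-1}(-\varepsilon+2\delta+5\delta^\varepsilon)\le0\qquad\text{in }\Omega .$$
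We have $\Phi\le0$ on $\{\eta=\delta(t+d)\}$. On the rest of the parabolic boundary, $\Phi\le r^\varepsilon$ and $\eta\ge\delta r$. Thus $z\ge\mu r^{-\varepsilon}\Phi$. Finally, $\Phi\ge\eta^\varepsilon/2$ when $\eta\ge t+d$.
\end{proof}

\begin{lemma}\label{lem:M0}
We have $M(r)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $M_0=\lim_{r\to0}M(r)$. Apply Lemma \ref{lem:wall} with $\delta=r$ and $r'=Rr$, where $R$ is fixed so that $C/(R-1)\le1/2$. This gives
$$\sup_{0<t\le Rr}|g(t,r)|\ge2M(r)-M(Rr)\longrightarrow M_0 .$$
Let $\tau^\infty$ be a limit of $\tau^r$ along a sequence $r\to0$, and put $g^\infty=1-\tau^\infty_\eta$. Then $|g^\infty|\le M_0$, with equality at some point of $[0,R]\times\{1\}$. By the strong maximum principle, $g^\infty\equiv\pm M_0$ for $t\ge R$.

By \eqref{eq:crocco}, $\tau^\infty$ is then independent of $t$ for $t\ge R$, and so is $\Psi^\infty=\int_0^\eta\sigma\,d\sigma/\tau^\infty$. On the other hand, $\Psi^\infty$ is the limit of the rescaled stream functions, by dominated convergence. Hence $\Psi^\infty_x=g^\infty$, and so $M_0=0$.
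\end{proof}

\subsection{The Logarithmic Gain}
We now read the equation as an ordinary differential equation in $\eta$. Set
$$\phi\coloneqq\tau-\eta=\lambda-\int_0^\eta g\,d\sigma,\qquad D\coloneqq\eta-\Psi=\int_0^\eta\frac\phi\tau\,d\sigma .$$
Then $D_t=g$. In $Q_r$ we have $|\tau-(\lambda+\eta)|\le M(r)\eta$, so \eqref{eq:bounds} yields
\begin{equation}\label{eq:DF}
|D-\eta F(\lambda/\eta)|\le CM(r)\eta,\qquad F(z)\coloneqq z\log(1+1/z).
\end{equation}
This also holds at $t=0$, with $F(0)=0$. Integrating $D_t=g$ from $t=0$ gives
\begin{equation}\label{eq:Dbound}
\|D\|_r\le CrM(r).
\end{equation}
Since $\lambda(t)>0$ for $t>0$, these bounds force $M(r)>0$. We decrease $r_0$ so that $M(r_0)$ is small, and define
$$m(r)\coloneqq M(r)/|\log M(r)|,\qquad \nu(t)\coloneqq\lambda(t)/t .$$

\begin{lemma}\label{lem:gain}
For $0\le t,t'\le r\le r_0$,
\begin{equation}\label{eq:gain}
|\lambda(t)-\lambda(t')|\le Cm(r)\big(|t-t'|+r\sqrt{M(r)}\big).
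\end{equation}
In particular, $\nu\le Cm$ and $\nu|\log\nu|\le CM$.
\end{lemma}

\begin{proof}
Write $M=M(r)$. Taking $\eta=r$ in \eqref{eq:DF} and \eqref{eq:Dbound} gives $F(\lambda/r)\le CM$. As $F$ is increasing and $F(z)\ge z\log2$ on $[0,1]$, we get $\lambda\le CMr$ on $[0,r]$.

Now take $\eta=\max\{|t-t'|,r\sqrt M\}$. Since $|D_t|\le M$, \eqref{eq:DF} gives
$$|F(\lambda(t)/\eta)-F(\lambda(t')/\eta)|\le CM .$$
Both arguments of $F$ are at most $C\sqrt M$. On that range, $F'(z)\ge\log(1/z)-1\ge\frac14|\log M|$, which proves \eqref{eq:gain}. The last assertions follow by taking $t'=0$ and $r=t$.
\end{proof}

In particular, for every fixed $\delta>0$,
\begin{equation}\label{eq:flat}
\sup_{Q_r\cap\{\eta\ge\delta t\}}\big(|\tau/\eta-1|+|\tau_\eta-1|\big)\to0\qquad\text{as }r\to0 .
\end{equation}

\subsection{The Order of Blow-off}
Let $L_j$ be the Laguerre polynomials. They are orthonormal in $L^2((0,\infty),e^{-\xi}d\xi)$ and satisfy $L_j(0)=1$. The polynomials
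$$p_j(t,\eta)\coloneqq t^jL_j(\eta/t)=\sum_{i=0}^j\binom ji\frac{(-\eta)^i}{i!}\,t^{j-i}$$
are, up to multiples, the homogeneous polynomial solutions of $h_x=(\eta h_\eta)_\eta$. The next proof is a three-scale argument in the manner of Simon \cite{Sim85}.

\begin{lemma}\label{lem:order}
Either $M(r)=O(r^N)$ for every $N$, in which case we set $k=\infty$, or there is an integer $k\ge0$ such that, for each $\varepsilon>0$,
\begin{equation}\label{eq:potter}
C_\varepsilon^{-1}\sigma^{k+\varepsilon}\le\frac{M(\sigma r)}{M(r)}\le C_\varepsilon\sigma^{k-\varepsilon}\qquad(0<\sigma\le1,\ 0<r\le r_0).
\end{equation}
In the second case, every sequence $r_n\to0$ has a subsequence along which $g(r_nt,r_n\eta)/M(r_n)$ converges to $\pm p_k/\|p_k\|_1$, locally uniformly in $\{t\ge0,\ \eta>0\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: compactness.} Suppose that $r_n\to0$ and that $g_n=g(r_n\,\cdot)/M(r_n)$ is bounded in $Q_R$. By \eqref{eq:flat}, a subsequence converges locally uniformly in $[0,R)\times(0,R)$ to a bounded solution of $h_x=(\eta h_\eta)_\eta$. With $\eta=|\xi|^2/4$ and $\xi\in\mathbb R^2$, this is the heat equation in a punctured disc. The puncture is removable for bounded solutions. Hence $h$ is smooth, and its Taylor polynomial $P\in\operatorname{span}\{p_0,\dots,p_N\}$ satisfies
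\begin{equation}\label{eq:taylor}
\|h-P\|_r\le C_N(r/R)^{N+1}\sup|h|\qquad\text{for }r\le R/2 .
\end{equation}
Moreover, $\|g_n\|_r\to\|h\|_r$ for $r<R$. Indeed, Lemma \ref{lem:wall} gives
$$\limsup_{n\to\infty}\|g_n\|_r\le\|h\|_{r'}+C\delta/(r'-r)\qquad\text{for }\delta<r<r'<R,$$
and we let $\delta\to0$ and then $r'\to r$. The opposite inequality follows from pointwise convergence.

\emph{Step 2: three scales.} Let $\beta>0$ be a noninteger. We claim that there is $\rho\in(0,1/2)$ such that, for all small $r$,
\begin{equation}\label{eq:three}
M(\rho r)\ge\rho^\beta M(r)\quad\Longrightarrow\quad M(\rho^2r)\ge\rho^\beta M(\rho r).
\end{equation}
If this fails for a given $\rho$, Step 1 with $R=1$ produces $h$ with $|h|\le1$, $\|h\|_\rho\ge\rho^\beta$ and $\|h\|_{\rho^2}\le\rho^\beta\|h\|_\rho$. Let $N=\lfloor\beta\rfloor$. Polynomials of degree at most $N$ satisfy $\|P\|_{\rho^2}\ge c_N\rho^N\|P\|_\rho$. So \eqref{eq:taylor} gives
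$$\|h\|_{\rho^2}\ge\rho^N\big(c_N-C_N\rho^{N+1-\beta}\big)\|h\|_\rho .$$
Since $N<\beta<N+1$, this is a contradiction when $\rho$ is small.

\emph{Step 3: conclusion.} Either the premise of \eqref{eq:three} fails for all small $r$, or it holds along a whole geometric sequence. As $M$ is positive and monotone, one of the inequalities
$$M(\sigma r)\le C\sigma^\beta M(r),\qquad M(\sigma r)\ge c\sigma^\beta M(r)$$
therefore holds for all $\sigma\le1$ and $r\le r_0$. Let $k\in[0,\infty]$ be the infimum of the $\beta$ for which the second holds. If $k=\infty$, then $M(r)=O(r^N)$ for every $N$.

Otherwise \eqref{eq:potter} holds, and Step 1 applies for every $R$. Each limit $h$ satisfies $\|h\|_1=1$ and $\|h\|_r\le C_\varepsilon\max\{r^{k-\varepsilon},r^{k+\varepsilon}\}$ for all $r>0$. Letting $R\to\infty$ in \eqref{eq:taylor} shows that $h$ is a polynomial. The growth bounds force it to be homogeneous of degree $k$. Thus $k$ is an integer and $h=\pm p_k/\|p_k\|_1$.
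\end{proof}

Since $1\le|\log M(\sigma r)|/|\log M(r)|\le C(1+|\log\sigma|)$, the function $m$ also satisfies \eqref{eq:potter}.

\section{The Blow-off Rate}\label{sec:rate}
In this section we derive an ordinary differential equation for the leading Laguerre coefficient of $D$. We then close it by means of the boundary condition $D(t,0)=0$.

\subsection{The Matching Identity}
Assume in this subsection that $k<\infty$. Fix a smooth cutoff $\chi(\eta)$, equal to $1$ on $[0,r_0/2]$ and supported in $[0,r_0)$. Integrals without limits are taken over $\eta\in(0,\infty)$.

\begin{lemma}\label{lem:test}
Let $\Gamma$ solve $\Gamma_t=(\eta\Gamma_\eta)_\eta$ and be smooth for $\eta\ge0$, with $\Gamma$ and $\Gamma_\eta$ decaying exponentially in $\eta$. Then, for $t\le r_0$,
\begin{equation}\label{eq:test}
\frac d{dt}\int\chi D\Gamma=\int\frac{\lambda^2}{(\lambda+\eta)^2}\,\Gamma+\int(e_0\Gamma+e_1\Gamma_\eta),
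\end{equation}
where, with $\overline M=M(t)(1+\eta/t)^{k+1}$,
\begin{equation}\label{eq:err}
|e_0|\le C\overline M^2,\qquad |e_1|\le C\overline M\min\{\lambda,\eta\}+C\overline M^2\eta .
\end{equation}
If in addition $|\Gamma|+t|\Gamma_\eta|\le Ne^{-\eta/(2t)}$ at the time $t$, then
\begin{equation}\label{eq:test2}
\frac d{dt}\int\chi D\Gamma=\lambda(t)\Gamma(t,0)+O\big(NtM(t)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $D_t=-\phi_\eta$, $\phi(t,0)=\lambda$, and $\phi-\eta D_\eta=\phi^2/\tau$. Integration by parts gives
$$\frac d{dt}\int\chi D\Gamma=\lambda\Gamma(t,0)+\int\chi\frac{\phi^2}\tau\Gamma_\eta+\int\chi'(\phi\Gamma-\eta D\Gamma_\eta),$$
and also
\begin{equation}\label{eq:parts}
\int\frac{\lambda^2}{(\lambda+\eta)^2}\,\Gamma=\lambda\Gamma(t,0)+\int\frac{\lambda^2}{\lambda+\eta}\,\Gamma_\eta .
\end{equation}
So \eqref{eq:test} holds with $e_0=\chi'\phi$ and $e_1=\chi\phi^2/\tau-\lambda^2/(\lambda+\eta)-\chi'\eta D$.

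For $\eta\ge r_0/2$, both errors are bounded, and $\overline M\ge c$ by \eqref{eq:potter}. For $\eta\le r_0/2$, put $G=\int_0^\eta g\,d\sigma$, so that $|G|\le C\overline M\eta$. Then $e_0=0$ and
$$e_1=\frac{G^2}\tau-\frac{G\lambda(\lambda+2\eta)}{\tau(\lambda+\eta)} .$$
This proves \eqref{eq:err}.

Under the additional hypothesis, the last integral in \eqref{eq:test} is $O(N(M\lambda+M^2t))$, and the last integral in \eqref{eq:parts} is $O(Nt\nu^2|\log\nu|)$. Both are $O(NtM^2)$ by Lemma \ref{lem:gain}.
\end{proof}

We use the test functions
$$K(t,\eta)\coloneqq t^{-1}e^{-\eta/t},\qquad K_j\coloneqq\frac{(-1)^j}{j!}\partial_t^jK=t^{-j-1}L_j(\eta/t)e^{-\eta/t},$$
and define $a_j(t)\coloneqq\int\chi DK_j$ and $E\coloneqq a_{k+1}$. By \eqref{eq:test2},
\begin{equation}\label{eq:ode}
a_j'(t)=t^{-j}\big(\nu(t)+O(M(t)^2)\big).
\end{equation}
By \eqref{eq:Dbound} and \eqref{eq:potter}, $|a_j|\le Ct^{1-j}M$, so $a_j(0+)=0$ for $j\le k$. Since $\nu\le Cm$ and $M^2=o(m)$, integrating \eqref{eq:ode} gives
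\begin{equation}\label{eq:low}
t^ja_j(2t)=O(tm(t))\quad(j\le k),\qquad t^{k+1}\big(E(2t)-E(t)\big)=O(tm(t)).
\end{equation}

\begin{lemma}\label{lem:match}
As $t\to0$, we have $E>0$, $t^kE\asymp M$, $\nu\asymp m$, and
\begin{equation}\label{eq:rough}
t^kE=\nu\big(|\log\nu|+O(1)\big).
\end{equation}
If $k=0$, then more precisely
\begin{equation}\label{eq:fine}
E=\nu\big(|\log\nu|-1-\gamma_E+o(1)\big).
\end{equation}
\end{lemma}

\begin{proof}
Unless another argument is shown, $\lambda,\nu,m,M$ are evaluated at $t$.

\emph{Step 1: the size of $E$.} We have
$$D(t,\eta)=\int_0^tg(t',\eta)\,dt'-\int_0^\eta\frac1{\tau(0,\sigma)}\int_0^\sigma g(0,\sigma')\,d\sigma'd\sigma .$$
If $g$ and $\tau$ are replaced by $p_k$ and $\eta$, the right-hand side becomes $p_{k+1}/(k+1)$. So, by Lemma \ref{lem:order}, along subsequences
$$\frac{D(t,t\xi)}{tM}\longrightarrow\pm\frac{L_{k+1}(\xi)}{(k+1)\|p_k\|_1}.$$
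The left-hand side is bounded by $C(1+\xi)^{k+2}$. Dominated convergence gives
\begin{equation}\label{eq:EM}
t^k|E(t)|\asymp M .
\end{equation}

\emph{Step 2: the range $t<t'<2t$.} Put
$$I(t)\coloneqq\int\chi D(2t,\eta)K(t,\eta),\qquad \kappa(z)\coloneqq\int_0^\infty\frac{z^2}{(z+\xi)^2}e^{-\xi}d\xi .$$
Then $0\le\kappa\le1$, $0\le\kappa'\le1$, and $\kappa(z)/z\to1$ as $z\to0$.

We integrate \eqref{eq:test} over $t'=t+h\in(t,2t)$, with $\Gamma=K(t'-t,\eta)$. The term at $t'=t$ vanishes because $|D|\le C\eta$; this is where the boundary condition enters. By \eqref{eq:err} and $\lambda(t')\le Ctm$, the error term at time $t+h$ is at most $CM\min\{1,tm/h\}+CM^2$. Its integral is $O(tM^2)$. Therefore
$$I(t)=\int_0^t\kappa(\lambda/h)\,dh+\int_0^t\Delta(h)\,dh+O(tM^2),\qquad \Delta(h)\coloneqq\kappa\Big(\frac{\lambda(t+h)}h\Big)-\kappa\Big(\frac\lambda h\Big).$$

Let $\mathcal E(z)=\int_z^\infty e^{-\sigma}d\sigma/\sigma$. We have $0\le\mathcal E(z)+\log z+\gamma_E\le2\sqrt z$ and $\int_0^\infty(1+\xi)^{-2}\log\xi\,d\xi=0$. By Fubini's theorem,
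$$\int_0^t\kappa(\lambda/h)\,dh=\lambda\int_0^\infty\frac{\mathcal E(\nu\xi)}{(1+\xi)^2}\,d\xi=\lambda\big(|\log\nu|-\gamma_E+O(\sqrt\nu)\big).$$
By \eqref{eq:gain}, $|\Delta(h)|\le Cm+\min\{1,Ctm\sqrt M/h\}$. Since $\sqrt M|\log m|\to0$, it follows that
\begin{equation}\label{eq:Delta}
\int_0^{\delta t}|\Delta(h)|\,dh\le C\delta\,tm+o(tm)\qquad\text{for }0<\delta\le1 .
\end{equation}

\emph{Step 3: the range $2t<t'<r_0$.} Now take
$$\Gamma(t',\eta)=K(t'-t,\eta)-\sum_{j=0}^{k+1}t^jK_j(t',\eta),\qquad\text{so that}\qquad\Gamma(t',0)=\frac{(t/t')^{k+2}}{t'-t}.$$
Taylor's formula gives $|\Gamma|+t'|\Gamma_\eta|\le Ct^{k+2}(t')^{-k-3}e^{-\eta/(2t')}$. Integrating \eqref{eq:test2} over $(2t,r_0)$ yields
$$\sum_{j=0}^{k+1}t^ja_j(2t)=I(t)+\int_{2t}^{r_0}\lambda(t')\Gamma(t',0)\,dt'+O\Big(t^{k+2}+\int_{2t}^{r_0}\Big(\frac t{t'}\Big)^{k+2}M(t')^2dt'\Big).$$
The error is $o(tm)$, by \eqref{eq:potter} for $m$, the relation $M^2=o(m)$, and dominated convergence. Combining this with Step 2, we obtain the matching identity
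\begin{equation}\label{eq:match}
\sum_{j=0}^{k+1}t^ja_j(2t)=\lambda\big(|\log\nu|-\gamma_E\big)+\int_0^t\Delta\,dh+\int_{2t}^{r_0}\frac{(t/t')^{k+2}}{t'-t}\lambda(t')\,dt'+o(tm).
\end{equation}

Both integrals are $O(tm)$, by \eqref{eq:Delta} and \eqref{eq:potter}. With \eqref{eq:low}, this gives $t^kE=\nu|\log\nu|+O(m)$. Since $m=o(M)$, \eqref{eq:EM} implies that $E>0$ and $\nu|\log\nu|\asymp M$. Hence $\nu\asymp m$, and \eqref{eq:rough} follows.

\emph{Step 4: the constant for $k=0$.} By \eqref{eq:ode} and \eqref{eq:rough}, $tE'/E\to0$ and $\nu\sim E/|\log E|$. Hence $\nu(Rt)/\nu(t)\to1$ locally uniformly in $R\in(0,\infty)$. This ratio is at most $C\max\{R^{1/2},R^{-1/2}\}$, because $\nu\asymp m$. Using \eqref{eq:ode}, dominated convergence, and \eqref{eq:Delta} for small $h/t$, we find
\begin{gather*}
\frac{a_0(2t)}\lambda\to2,\qquad \frac{t(E(2t)-E(t))}\lambda\to\log2,\qquad \frac1\lambda\int_0^t\Delta\,dh\to\int_0^1\frac{(1+R)-1}R\,dR=1,\\
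\frac1\lambda\int_{2t}^{r_0}\frac{(t/t')^2}{t'-t}\lambda(t')\,dt'\to\int_2^\infty\frac{dR}{R(R-1)}=\log2 .
\end{gather*}
After division by $\lambda$, \eqref{eq:match} therefore reads
$$2+\log2+E/\nu=|\log\nu|-\gamma_E+1+\log2+o(1),$$
which is \eqref{eq:fine}.
\end{proof}

\subsection{Classification of Rates}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $k$ be as in Lemma \ref{lem:order}. The listed behaviors are mutually exclusive, so it suffices to verify the one that corresponds to $k$. If $k=\infty$, then $\lambda\le CtM(t)=O(t^N)$ for every $N$.

Let $k<\infty$, and put $s=|\log t|$ and $\ell=|\log\nu|$. Since $M^2\asymp\nu^2\ell^2$, \eqref{eq:ode} gives
\begin{equation}\label{eq:logE}
-\frac{d\log E}{ds}=\frac\nu{t^kE}\big(1+O(\nu\ell^2)\big).
\end{equation}

Suppose that $k\ge1$. Then $\ell\asymp s$, by \eqref{eq:potter} and $\nu\asymp m$. By \eqref{eq:rough}, the right-hand side of \eqref{eq:logE} is $1/(\ell+O(1))$, so $|\log E|\le C\log s$. Taking logarithms in \eqref{eq:rough} gives $\ell=ks+O(\log s)$. Hence
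$$-\frac{d\log E}{ds}=\frac1{ks}+O\Big(\frac{\log s}{s^2}\Big),$$
and $s^{1/k}E$ has a positive limit. Since $\lambda\sim t^{k+1}E/(ks)$, (ii) follows.

Suppose that $k=0$, and put $J=-\log E$. Then $J\to\infty$, because $E\asymp M$. By \eqref{eq:fine}, $J=\ell-\log\ell+o(1)$, that is, $\ell=J+\log J+o(1)$. By \eqref{eq:logE} and \eqref{eq:fine},
$$\frac{ds}{dJ}=\ell-1-\gamma_E+o(1)=J+\log J-1-\gamma_E+o(1).$$
Integrating, we get
$$s=\tfrac12J^2+J\log J-(2+\gamma_E)J+o(J)=\tfrac12\big(J+\log J-2-\gamma_E\big)^2+o(J).$$
Thus $\sqrt{2s}=\ell-2-\gamma_E+o(1)$. As $\lambda=te^{-\ell}$, this is \eqref{eq:law}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:exist}(v), $g\ge0$. Suppose that $g$ vanishes at a point with $t\ge0$ and $\eta>0$. By the strong maximum principle, $g(t_1,\cdot)\equiv0$ on $(0,1)$ for some $t_1>0$. Then $w_\psi=2\tau\ge2\lambda(t_1)$ for all $\psi$, which contradicts $w\le1$. So $g>0$ for $t\ge0$ and $\eta>0$.

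By \eqref{eq:flat}, Lemma \ref{lem:hopf} applies to $g$ with $B=\tau^2/\eta$, $\varepsilon=1/2$, $d=0$, and $r$ small. It gives $M(t)\ge g(t,t)\ge c\sqrt t$. Hence $k=0$, and \eqref{eq:law} holds.

The level curve $\{u=\eta\}$ has height $\int_0^\eta d\sigma/\tau$. By \eqref{eq:bounds}, it suffices to consider $\eta=r_0$. In that case the height differs from $\log(1+r_0/\lambda)$ by at most
$$CM(t)\log(1+1/\nu)+C\int_t^{r_0}M(\sigma)\frac{d\sigma}\sigma .$$
This is bounded, because $M\asymp\nu\ell\asymp\sqrt s\,e^{-\sqrt{2s}}$. So the height is $|\log\lambda|+O(1)=s+\sqrt{2s}+O(1)$.
\end{proof}

\subsection{Genericity}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Fix $\varepsilon\in(0,1/2)$, let $\delta$ be as in Lemma \ref{lem:hopf}, and put $S=\{\theta:k(\theta)\ge j\}$. For each $\theta\in S$, there are a rational $r\in(0,X(\theta)/4)$ and integers $N,N'$ such that the corresponding solution has the following properties:
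\begin{enumerate}
\item[(a)] $|\tau/\eta-1|+|\tau_\eta-1|\le\delta/20$ in $Q_{2r}\cap\{\eta\ge\delta t\}$;
\item[(b)] $\|D\|_\rho\le N\rho^{j+1-\varepsilon}$ for $\rho\le2r$;
\item[(c)] $2/N\le\Psi\le N/2$ in $(0,2r]\times[\delta r,r]$, and $\varphi\not\equiv0$ on $[2/N,N/2]$;
\item[(d)] $w^{-1}+|w_\psi|+|w_{\psi\psi}|\le N'$ for $0<x<X(\theta)$ and $1/N\le\psi\le N$.
\end{enumerate}
Indeed, (a) is \eqref{eq:flat}, (b) follows from \eqref{eq:Dbound} and Lemma \ref{lem:order}, and (c) follows from \eqref{eq:bounds}. For (d), the bound $\Psi\le C\eta$ gives $w\ge c\min\{\psi^2,1\}$, and Schauder estimates hold up to $x=0$ because $w_0\in C^3$.

Thus $S$ is a countable union of sets $S'$ on each of which $r,N,N'$ are fixed and $X(\theta)$ varies by less than $r/2$. Take $\theta<\theta'$ in one such $S'$. The constants below are independent of this pair. By Lemma \ref{lem:exist}(iv), $d\coloneqq X(\theta')-X(\theta)\ge0$ and $\omega\coloneqq w^{\theta'}-w^\theta\ge0$. Moreover,
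$$\omega_x+\omega_\psi=\sqrt{w^\theta}\,\omega_{\psi\psi}+\frac{w^{\theta'}_{\psi\psi}}{\sqrt{w^\theta}+\sqrt{w^{\theta'}}}\,\omega,\qquad \omega|_{x=0}\ge(\theta'-\theta)\varphi .$$
By (d), this equation is uniformly parabolic with bounded coefficients for $1/N\le\psi\le N$. A barrier near $x=0$ and the Harnack inequality give
$$\omega\ge c(\theta'-\theta)\qquad\text{for }r\le x<X(\theta),\quad 2/N\le\psi\le N/2 .$$

Let $z=\Psi^\theta-\Psi^{\theta'}\ge0$, where both functions are evaluated at the same $(x,\eta)$, and put $t=X(\theta)-x$. By (c) and (d),
$$N'z\ge w^{\theta'}(x,\Psi^\theta)-w^{\theta'}(x,\Psi^{\theta'})=\omega(x,\Psi^\theta)\ge c(\theta'-\theta)\qquad\text{in }(0,r]\times[\delta r,r].$$
By \eqref{eq:crocco}, $z_x=(Bz_\eta)_\eta$ with $B=\tau^\theta\tau^{\theta'}/\eta$. Property (a) shows that $B$ satisfies the hypothesis of Lemma \ref{lem:hopf}. For $d<\rho\le r/2$, we evaluate at $(t,\eta)=(\rho,2\rho)$ and use (b) to get
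$$c(\theta'-\theta)\rho^\varepsilon\le z=D^{\theta'}-D^\theta\le C\rho^{j+1-\varepsilon}.$$
Letting $\rho\downarrow d$ gives
$$\theta'-\theta\le C\big(X(\theta')-X(\theta)\big)^{j+1-2\varepsilon}.$$
So $S'$ is the image of a subset of $\mathbb R$ under a H\"older map of exponent $j+1-2\varepsilon$, and its dimension is at most $1/(j+1-2\varepsilon)$. The same bound holds for the countable union $S$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHV01} D.~Andreucci, M.~A.~Herrero and J.~J.~L.~Vel\'azquez, \emph{The classical one-phase Stefan problem: a catalog of interface behaviors}, Surveys Math. Indust. \textbf{9} (2001).
\bibitem{CSW65} D.~Catherall, K.~Stewartson and P.~G.~Williams, \emph{Viscous flow past a flat plate with uniform injection}, Proc. Roy. Soc. London Ser. A \textbf{284} (1965).
\bibitem{CGMN22} C.~Collot, T.-E.~Ghoul, N.~Masmoudi and V.~T.~Nguyen, \emph{Refined description and stability for singular solutions of the 2D Keller--Segel system}, Comm. Pure Appl. Math. \textbf{75} (2022).
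\bibitem{DM19} A.-L.~Dalibard and N.~Masmoudi, \emph{Separation for the stationary Prandtl equation}, Publ. Math. IH\'ES \textbf{130} (2019).
\bibitem{DGIM26} K.~G.~Duong, T.-E.~Ghoul, S.~Iyer and Y.~Maekawa, \emph{Boundary-layer separation beyond the square-root law}, arXiv:2610.01689.
\bibitem{Gol48} S.~Goldstein, \emph{On laminar boundary-layer flow near a position of separation}, Quart. J. Mech. Appl. Math. \textbf{1} (1948).
\bibitem{HR19} M.~Had\v zi\'c and P.~Rapha\"el, \emph{On melting and freezing for the 2D radial Stefan problem}, J. Eur. Math. Soc. \textbf{21} (2019).
\bibitem{HV97} M.~A.~Herrero and J.~J.~L.~Vel\'azquez, \emph{On the melting of ice balls}, SIAM J. Math. Anal. \textbf{28} (1997).
\bibitem{LY23} K.-A.~Lee and H.~Yun, \emph{Boundary regularity for viscosity solutions of fully nonlinear degenerate/singular parabolic equations}, arXiv, May 2023.
\bibitem{Lie96} G.~M.~Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
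\bibitem{Miz22} N.~Mizoguchi, \emph{Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system}, Comm. Pure Appl. Math. \textbf{75} (2022).
\bibitem{OS99} O.~A.~Oleinik and V.~N.~Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.
\bibitem{SWZ21} W.~Shen, Y.~Wang and Z.~Zhang, \emph{Boundary layer separation and local behavior for the steady Prandtl equation}, Adv. Math. \textbf{389} (2021).
\bibitem{Sim85} L.~Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math. \textbf{1161}, Springer, 1985.
\bibitem{Vaz07} J.~L.~V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford University Press, 2007.
\end{thebibliography}

\end{document}
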